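\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\tg}{\widetilde g}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\qed\medskip}

\begin{document}

\title{Einstein metrics of negative scalar curvature on the six-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The standard sphere $S^6$ is shown to carry Einstein metrics of negative scalar curvature, with arbitrarily large volume for a fixed Einstein constant. The same is proved for $S^1\times S^5$ and its connected sums. The metrics are obtained from products of hyperbolic 3-manifolds by inserting Atiyah--Hitchin metrics along a surface and Riemannian Schwarzschild metrics along two short circles.
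\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the existence of solutions of the Einstein equation
\begin{equation}\label{ein}
Ric_g=\Lambda g,\qquad \Lambda<0,
\end{equation}
on closed manifolds. Conformally compact solutions come in large families and can be studied through their Cauchy data at infinity, as in \cite{An1}. On a closed manifold there are no boundary data to vary, and solutions are much harder to find. The classical examples are the locally symmetric spaces and the K\"ahler--Einstein metrics of Aubin \cite{Au} and Yau \cite{Ya}. Anderson \cite{An2} constructed others by Dehn filling the cusps of hyperbolic manifolds, cf.~also Bamler \cite{Ba}. Fine--Premoselli \cite{FP} and Hamenst\"adt--J\"ackel \cite{HJ} obtained examples on branched covers. The K\"ahler examples have $b_2>0$, and the others just listed are aspherical.

On the other hand, every manifold of dimension at least 3 has a metric of negative Ricci curvature \cite{Lo}, and no topological obstruction to \eqref{ein} is known in dimensions above 4. The sphere is the natural case in which to test whether there is one. Our main result is the following.

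\begin{theorem}\label{t1}
The standard sphere $S^6$ admits smooth metrics $g$ with
$$Ric_g=-2g$$
and with arbitrarily large volume.
\end{theorem}

The previously known Einstein metrics on $S^6$, namely the round metric and those of B\"ohm \cite{Bo} and Foscolo--Haskins \cite{FH}, have positive scalar curvature. To our knowledge, Theorem \ref{t1} gives the first solutions of \eqref{ein} on a sphere of any dimension. The question whether one manifold can carry Einstein metrics of both signs was raised in \cite[p.~19]{Be}. It was answered in dimensions $4m\geq 8$, using products of complex surfaces, by Catanese--LeBrun \cite{CL}; see also \cite{LL}. Theorem \ref{t1} shows that this happens on a sphere. Since the volume is locally constant on the moduli space of solutions of \eqref{ein} \cite[Ch.~12]{Be}, that space has infinitely many components on $S^6$. In dimension 4, by contrast, the Gauss--Bonnet formula bounds the volume.

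\medskip

The products $S^1\times S^2$ and $S^1\times S^3$ are the standard examples of manifolds with no Einstein metric at all. Our second result shows that this pattern does not persist.

\begin{theorem}\label{t2}
For every $k\geq1$, the connected sum of $k$ copies of $S^1\times S^5$ admits metrics with $Ric_g=-2g$ and arbitrarily large volume.
\end{theorem}

If $g$ is rescaled so that $Ric_g=-5g$, then $dr^2+\cosh^2r\,g$ is a conformally compact Einstein metric. Theorem \ref{t1} thus also gives the following.

\begin{corollary}
There are conformally compact Einstein metrics on $S^6\times[0,1]$.
\end{corollary}

So a spherical boundary component does not force the conformal infinity to be connected, as a component of positive Yamabe type does \cite{WY}.

\medskip

The construction starts from a product $Y_0\times Y_1$ of closed hyperbolic 3-manifolds containing very short geodesics. To obtain a sphere, one has to remove the fundamental classes of the two factors as well as the fundamental group. For the first task we divide by an involution which is a point reflection on $Y_0$ and a mirror reflection on $Y_1$. Near its fixed set the quotient looks like $(\R^3\times S^1)/\pm1$ times a surface, with a short circle. After changing the Dehn filling of $Y_0$, we replace this orbifold by the Atiyah--Hitchin manifold. In effect, the mirror is capped off by an \emph{acyclic} 4-manifold. For the second task we perform surgery on two short circles, by inserting the Riemannian Schwarzschild metric on $\R^2\times S^4$.

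The fillings in \cite{An2} retain all the continuous symmetries of the cusp. The isometry extension theorem of \cite{An1} asserts that conformally compact fillings with $\pi_1(M,\partial M)=0$ always inherit such symmetries, but Delay \cite{De} has recently found counterexamples. Both pieces used here break the local symmetries of the region they fill. The Schwarzschild pieces can be moved, and the resulting finite-dimensional obstruction is removed by maximizing the action over their positions.

The use of the Atiyah--Hitchin metric at the fixed points of an involution on a collapsed circle bundle is due to Sen \cite{Se}, and was made rigorous for K3 surfaces by Foscolo \cite{Fo}. Our acyclic 4-manifold is related to Kawauchi's rational homology balls \cite{Ka2}. The insertion of small Schwarzschild metrics into spaces with a circle factor is familiar in physics from \cite{GPY}.

The linearized equation on the three model spaces is studied in \S2. The manifolds and approximate solutions are constructed in \S3, the linear estimates are proved in \S4, and the proofs of Theorems \ref{t1} and \ref{t2} are completed in \S5.

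\section{Model Spaces and Infinitesimal Deformations.}

On symmetric bilinear forms, set
$$L=\nabla^*\nabla-2\mathring R,\qquad \beta=\delta+\tfrac12d\,tr,$$
where $\delta=-\mathrm{div}$ and $\mathring Rg=Ric$. Also $\delta^*X=\frac12\mathcal L_Xg$, and $\Delta=-\nabla^*\nabla$ on functions. At an Einstein metric, the linearization of $Ric-\Lambda g$ is $\frac12L-\delta^*\beta$. In collapsed regions, Schauder estimates are applied after pulling back by the exponential map.

We begin with products. The following estimate does not depend on the injectivity radius.

\begin{lemma}\label{prod}
Let $Y_0$, $Y_1$ be closed hyperbolic 3-manifolds of diameter at most $D$, with $D\geq2$. Then on $Y_0\times Y_1$,
$$\sup|h|\leq CD^2\sup|Lh|,$$
where $C$ is an absolute constant.
\end{lemma}

\pf The operator $L$ preserves the splitting into $S^2T^*Y_0$, $T^*Y_0\otimes T^*Y_1$ and $S^2T^*Y_1$. By symmetry it suffices to treat the first two summands. On these, $L=L_0+\nabla_1^*\nabla_1$, where $L_0$ differentiates along $Y_0$ and $\nabla_1$ along $Y_1$. The operator $L_0$ is $\nabla^*\nabla-2$ on trace-free forms, $\nabla^*\nabla+4$ on pure trace forms, and $\nabla^*\nabla$ on 1-forms. The Weitzenb\"ock formulas give $\nabla^*\nabla\geq3$ in the first case \cite[Ch.~12H]{Be} and $\nabla^*\nabla\geq2$ in the last. Hence $L_0\geq1$ on $L^2(Y_0)$.

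Fix $x\in Y_0$, let $w=\exp(-(1-D^{-1})\,dist(x,\cdot))$, and define a function on $Y_1$ by $u=\int_{Y_0}w^2|h|^2$. Then
$$\int_{Y_0}\langle L_0h,w^2h\rangle\geq\int_{Y_0}(w^2-|\nabla w|^2)|h|^2\geq u/D.$$
At a maximum point of $u$ one also has $\int_{Y_0}\langle\nabla_1^*\nabla_1h,w^2h\rangle\geq0$. It follows that
$$\sup u\leq D^2\sup|Lh|^2\int_{Y_0}w^2.$$
By Bishop--Gromov, $vol\,B(x,j)\leq Ce^{2j}vol\,B(x,1)$, so that $\int w^2\leq CD\,vol\,B(x,1)$. Thus the mean of $|h|^2$ over any product of unit balls is at most $CD^3\sup|Lh|^2$. Since $\Delta|h|\geq-C|h|-|Lh|$, the result follows from the mean value inequality under a lower Ricci bound \cite{SC}.
\epf

Next we recall the Atiyah--Hitchin manifold $(\A,g_\A)$; see \cite{AH}, \cite{GM} and \cite[\S3]{Fo}. It is a complete hyperk\"ahler 4-manifold with an isometric $SO(3)$ action, and it deformation retracts onto $\R P^2$. To describe its end, let $(s,\theta,z)$ be cylindrical coordinates of $x\in\R^3$, let $\psi\in\R/2\pi\Z$, and put
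\begin{equation}\label{GH}
g_{GH}=V|dx|^2+V^{-1}\Theta^2,\qquad V=1-\frac2{|x|},\qquad \Theta=d\psi+\frac{2z}{|x|}\,d\theta .
\end{equation}
This is a metric on a circle bundle over $\{|x|>2\}$, with fibre coordinate $\psi\pm2\theta$ near the two halves of the $z$-axis. The end of $\A$ is the quotient of the end of this bundle by $(x,\psi)\mapsto(-x,-\psi)$, and $g_\A-g_{GH}$ decays exponentially with all derivatives. The rotations in $\theta$, with $\psi$ fixed, extend to isometries of $\A$. The circle fibre generates $\pi_1(\A)=\Z_2$.

\begin{lemma}\label{AH}
Suppose $Lh=0$ on $\A\times\R^2$, and $h$ is bounded and $O(|x|^{-\nu})$ for some $\nu>0$, uniformly along $\R^2$. Then $h=0$.
\end{lemma}

\pf Write $L=L_\A-\Delta_{\R^2}$. Orient $\A$ so that $\Lambda^+$ is trivialized by parallel forms. On $S^2_0T^*\A=\Lambda^+\otimes\Lambda^-$, the operator $L_\A$ consists of three copies of the Hodge Laplacian on $\Lambda^-$. On all other components it is $\nabla^*\nabla$. Thus $L_\A\geq0$.

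Let $f$ be a smooth compactly supported tensor on $\A$, and let $\phi$ be a function on $\R^2$ with $\hat\phi\in C_c^\infty(\R^2\setminus0)$. The tensor with Fourier transform $\hat\phi(\xi)(L_\A+|\xi|^2)^{-1}f$ decays exponentially on $\A$ and rapidly on $\R^2$, and $L$ maps it to $\phi f$. Hence $h$ is orthogonal to $\phi f$. The bounded function $\int_\A\langle h,f\rangle$ on $\R^2$ therefore has Fourier transform supported at $0$, and so is constant. This shows that $h$ is independent of $\R^2$.

The maximum principle now disposes of the components on which $L_\A=\nabla^*\nabla$. It remains to consider a decaying anti-self-dual form $\omega$ in the kernel of the Hodge Laplacian; compare \cite{Hi}. One has $\Delta|\omega|\geq-C|x|^{-3}|\omega|$. The barriers $|x|^{-\alpha}$, $0<\alpha<1$, together with elliptic estimates, give $\nabla^j\omega=O(|x|^{-3/4-j})$. Integration by parts then gives $d\omega=0$.

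On the double cover of the end, the derivative bounds show that $\omega$ agrees with its average over the fibres up to $O(|x|^{-\infty})$. Here $d\Theta=-*dV$, and the self-dual forms of \eqref{GH} are spanned by $dx_j\wedge\Theta-V*dx_j$. The closed anti-self-dual form $\omega$ can thus be written
$$\omega=du\wedge\Theta+V*du+O(|x|^{-\infty}),\qquad \Delta_{\R^3}(Vu)=O(|x|^{-\infty}).$$
The function $u(x)$ grows sublinearly, and may be taken odd because $\omega$ is invariant under the involution. Hence $u=O(|x|^{-2})$ and $\omega=O(|x|^{-3})$. Since $H^2(\A;\R)=0$, we have $\omega=d\eta$, and $\eta$ is bounded once it is put in radial gauge on the end. Then
$$\int_\A|\omega|^2=-\lim_{r\to\infty}\int_{|x|=r}\eta\wedge\omega=0 .$$
\epf

The third model is the Ricci-flat Schwarzschild metric on $\R^2\times S^4$,
\begin{equation}\label{Sch}
g_S=F\,d\tau^2+F^{-1}dr^2+r^2g_{S^4},\qquad F=1-r^{-3},\quad r\geq1,\quad \tau\in\R/\tfrac{4\pi}3\Z .
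\end{equation}
Let $e_0=F^{-1/2}\partial_\tau$ and $e_1=F^{1/2}\partial_r$, and let a prime denote the derivative along $e_1$. Put $p=F'/2F$ and $\sigma=r'/r$, so that
$$p^2=\frac{9}{4r^8F},\qquad p\sigma=\tfrac32r^{-5},\qquad \sigma^2=r^{-2}-r^{-5}.$$
The curvature operator is diagonal. The sectional curvature is $6r^{-5}$ along $\R^2$, $r^{-5}$ along $S^4$, and $-\frac32r^{-5}$ on mixed planes.

For $v\in\R^5$ and $n\in S^4$, let $u_v=\phi(r)\langle v,n\rangle$ be the harmonic function determined by the regular solution of
\begin{equation}\label{phi}
\phi''+(p+4\sigma)\phi'=4r^{-2}\phi,\qquad \phi=r-\tfrac16r^{-2}+O(r^{-4}).
\end{equation}
Its Hessian $\kappa_v=\nabla^2u_v$ is transverse-traceless and satisfies $L\kappa_v=0$. It represents a translation of the black hole. From \eqref{phi}, $\kappa_v=O(r^{-4})$ and
\begin{equation}\label{kas}
\kappa_v(e_0,e_0)=\tfrac32r^{-4}\langle v,n\rangle+O(r^{-6}),\qquad \kappa_v(e_1,\cdot)=\tfrac12r^{-4}\langle v,\cdot\rangle+O(r^{-6}).
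\end{equation}
The next result is a Riemannian counterpart of the mode stability theorem of Ishibashi--Kodama \cite{IK}. We give a direct proof.

\begin{lemma}\label{S}
If $Lh=0$ for the metric $g_S$, and $h=O(r^{-\nu})$ for some $\nu>0$, then $h=\kappa_v$ for some $v$.
\end{lemma}

\pf The trace and divergence of $h$ are harmonic and decay, so they vanish. The barriers $r^{-\alpha}$, $0<\alpha<3$, give $h=O(r^{-2})$, and hence
\begin{equation}\label{en}
\int|\nabla h|^2=2\int\langle\mathring Rh,h\rangle .
\end{equation}
Let $a=h(e_0,e_0)$ and $b=h(e_1,e_1)$. Let $u$ be the component of $h$ along the unit trace-free form which is a multiple of the metric on each of $T\R^2$ and $TS^4$; it is a constant multiple of $a+b$. Let $h^\perp$ be the remainder. This splitting is parallel along $e_0$ and $e_1$, and
$$2\langle\mathring Rh,h\rangle\leq18r^{-5}u^2+3r^{-5}|h^\perp|^2.$$
We use the inequality $\int|f'|^2\geq-\int w^{-1}\Delta w\,|f|^2$, valid for radial $w>0$. With $w=r^{-3}$, it gives $\int|(h^\perp)'|^2\geq9\int r^{-5}|h^\perp|^2$. Suppose $u$ has mean zero on each $\tau$-circle. Then $u$ vanishes at $r=1$, and the choice $w=F^{1/2}r^{-3}$ gives
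$$\int (u')^2+(e_0u)^2\geq\int\Big(18r^{-5}-p^2+\frac9{4F}\Big)u^2 .$$
Since $p^2<9/4F$, \eqref{en} forces $h=0$ in this case. Applying this to the difference between $h$ and its $\tau$-average, we see that $h$ is always independent of $\tau$. Moreover, it now suffices to show that $a=b=0$ after subtracting some $\kappa_v$.

Using $tr\,h=0$ and $\delta h=0$, the $(0,0)$ and $(1,1)$ components of $Lh=0$ become
\begin{equation}\label{ab}
\begin{split}
&\Delta a+2p^2(b-a)+2p\sigma(a+5b)=0,\\
&\Delta b+4\sigma b'+2p^2(a-b)+6p\sigma(a+b)+2\sigma^2(a+5b)=0 .
\end{split}
\end{equation}
The off-diagonal coefficients of this system are positive. Expand it in spherical harmonics of degree $l$. For $l=1$, the tensors $\kappa_v$ give the solution $(a_1,b_1)=(p\phi',\phi'')$. Clearly $a_1>0$, and $b_1=a_1$ at $r=1$. Differentiating \eqref{phi} shows that $b_1'=(p^2+r^{-5})\phi'>0$ at any zero of $b_1$. Hence $b_1>0$ everywhere.

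Let $(a,b)$ now denote the radial coefficients of a harmonic of degree $l\geq1$. The indicial exponents of \eqref{ab} at infinity are $l$, $l-2$, $-l-3$ and $-l-5$. So $(a,b)=O(r^{-l-3})$, and when $l=1$ we may subtract some $\kappa_v$ to obtain $(a,b)=o(r^{-4})$. By \eqref{kas}, the ratios $a/a_1$ and $b/b_1$ tend to $0$ at infinity. If $(a,b)\neq0$, then after a change of sign there is $t>0$ such that $U_1=ta_1-a$ and $U_2=tb_1-b$ are non-negative, and one of them has a zero. Both are positive near infinity, and $(U_1,U_2)$ is a supersolution of the system of degree $l$.

The strong maximum principle excludes a zero with $r>1$. At $r=1$ the two functions agree, so both would vanish there. Adding the two inequalities cancels the singular terms $p^2(U_1-U_2)$. With $U=U_1+U_2$, we get
$$U''+(p+4\sigma)U'+4\sigma U_2'\leq CU$$
near $r=1$. The functions $U_1$, $U_2$ are even and analytic in the distance $d$ to $\{r=1\}$. If $U\sim cd^j$ with $c>0$ and $j\geq2$, the left side is asymptotic to $cj^2d^{j-2}$, which is a contradiction.

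For $l=0$, average $h$ over $O(2)\times O(5)$. This gives a spherically symmetric infinitesimal Ricci-flat deformation which is smooth at $r=1$. By the linearized Birkhoff theorem, it equals $cg_S+\mathcal L_{fe_1}g_S$ for a constant $c$ and a smooth radial field $fe_1$. Both $c+2pf$ and $c+2\sigma f$ tend to $0$, and $p/\sigma\to0$, so $c=0$. Then $\mathrm{div}(fe_1)=0$, and hence $f=0$.
\epf

\section{The Manifolds and the Approximate Solutions.}

Fix $k\geq0$; the case $k=0$ will give Theorem \ref{t1}. From now on $q$ is a large integer prime to 6, and constants are independent of $q$.

We use hyperbolic Dehn filling in the following form \cite{Th1}, \cite{NZ}. If the cusps of a finite-volume hyperbolic 3-manifold are filled along classes tending to infinity, the resulting manifolds or orbifolds are eventually hyperbolic. The metrics converge on compact sets and the volumes converge. The cusps are replaced by tubes about short geodesics, with radii tending to infinity. On each cusp group, the complex length is a homomorphism taking the value $2\pi i$ on the filling class, and the ratio of its values on a basis tends to a non-real number.

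\medskip

{\bf The first factor.} Let $K\subset S^3$ be the knot $10_{99}$, with meridian $\mu$ and longitude $\lambda$. It is hyperbolic and negative amphichiral, with Alexander polynomial $(t^2-t+1)^4$; see \cite{KI}. Only these properties of $K$ will be used. Let $Y_0$ be the $q$-fold cyclic cover of $S^3$ branched along $K$. The order of $H_1(Y_0)$ is the absolute value of the product of the Alexander polynomial over the $q^{\rm th}$ roots of unity. This is $1$, so $Y_0$ is an integral homology sphere.

For large $q$, $Y_0$ is hyperbolic. The branch curve $\Gamma$ is a geodesic of length $\ell$, and $q\ell$ tends to a positive limit. Every point lies within distance $O(\log q)$ of $\Gamma$.

By \cite{Ka1}, there is an involution reversing the orientations of both $S^3$ and $K$. By Mostow rigidity, we may take it to be an isometry of the orbifold $Y_0/\Z_q$. Its fixed set is either two points of $K$ or a 2-sphere, and the latter would make $K$ trivial or composite. On a tube about $K$ it is therefore a glide reflection along the meridian. It follows that the tube about $\Gamma$ has the form
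$$ds^2+\sinh^2s\,d\theta^2+\cosh^2s\,dt^2,\qquad \theta\in\R/2\pi\Z,\quad t\in\R/\ell\Z,$$
where the $t$-circles represent $\lambda$. The deck group is generated by $\varphi(\theta,t)=(\theta+2\pi/q,t)$. Since $q$ is odd, the involution has a lift
$$\iota(\theta,t)=(\theta+\pi,-t).$$
This is an involution of $Y_0$ which commutes with $\varphi$ and has no fixed points off $\Gamma$.

\medskip

{\bf The second factor.} Let $H$ be an orientable handlebody of genus $k+2$, and let $J_1\cup J_2\subset H$ be a link representing two members of a free basis of $\pi_1(H)$. By the theorems of Myers \cite{My} and Thurston \cite{Th2}, the link can be chosen in its homotopy class so that its complement is hyperbolic of finite volume, with $\partial H$ totally geodesic. Choose meridians $\mu_i$ and longitudes $\lambda_i$, and let $\Omega$ be the filling along $\mu_i+q\lambda_i$.

The Dehn filling theorem, applied to the double, shows that $\Omega$ is hyperbolic with geodesic boundary. The core geodesics represent $\lambda_i$. Their lengths multiplied by $q^2$, and their rotation angles multiplied by $q$, have non-zero limits.

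Send each basis element of $\pi_1(H)$ to $1\in\Z_q$. This induces a homomorphism $\pi_1(\Omega)\to\Z_q$ with $\lambda_i\mapsto1$. Let $\hat\Omega$ be the corresponding cover and $Y_1$ its double. Each core has connected preimage in $\hat\Omega$, of length $O(1/q)$. Hence
\begin{equation}\label{diam}
diam\,Y_0+diam\,Y_1=O(\log q).
\end{equation}
Let $z$ be the signed distance to $\partial\hat\Omega$ in $Y_1$, and fix $z_0<\frac12$ so that $\{|z|\leq3z_0\}$ is a collar for all large $q$.

\medskip

{\bf Capping off the mirror.} Regard $(s,\theta,z)$ as cylindrical coordinates of $x\in\R^3$. Fix a smooth function $A(s,z)$ on $\R^3\setminus0$, odd in $z$, with the following properties:
\begin{itemize}
\item[(i)] $A=2z/|x|$ for $|x|\leq z_0$;
\item[(ii)] $A=2$ on the positive $z$-axis, and $A=0$ for $s\geq1$;
\item[(iii)] for $z\geq2z_0$, $A$ depends only on $s$, and equals $2$ for $s\leq\frac12$.
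\end{itemize}
On the region $0<s\leq1$ of $Y_0\times Y_1$, replace the product metric by
\begin{equation}\label{tw}
ds^2+\sinh^2s\,d\theta^2+\cosh^2s\Big(dt+\frac{\ell}{2\pi}A\,d\theta\Big)^2+g_{Y_1}.
\end{equation}
For $\pm z>0$ this extends smoothly over $s=0$, with circle coordinate $t\pm\ell\theta/\pi$. Call the resulting manifold $\mathcal T$; it has no points over $x=0$. The part $z\geq2z_0$ is a Riemannian product, whose first factor $Y$ is the filling of $Y_0\setminus\Gamma$ along $q\mu-2\lambda$.

Let $\Z_q$ act on $\mathcal T$ diagonally, and let $\Z_2$ act by $\iota$ together with the reflection of $Y_1$. This is a free isometric action of $\Z_q\times\Z_2$. Near $x=0$, with $\psi=2\pi t/\ell$, the circle bundle and the involution are exactly those of \eqref{GH}. We can therefore close up $\mathcal T/(\Z_q\times\Z_2)$ by attaching $(\A\times\partial\hat\Omega)/\Z_q$, with the metric $(\ell/2\pi)^2g_\A+g_{\partial\hat\Omega}$. For $|x|\gg\ell$, this metric differs from \eqref{tw} by $O(|x|^2+\ell/|x|)$, and each derivative costs a factor $|x|^{-1}$. Interpolating between them on $\ell^{1/3}\leq|x|\leq2\ell^{1/3}$ gives a closed Riemannian manifold $(M_0,g_0)$.

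Topologically, $M_0$ is the union of a $Y$-bundle $B$ over $\Omega$ and a $W$-bundle over $\partial\Omega$. Here $W$ is a compact 4-manifold with boundary $Y$, over which $\varphi$ extends. Thus
\begin{equation}\label{Z}
M_0=\partial Z_0,\qquad Z_0=(W\times\hat\Omega)/\Z_q .
\end{equation}

\begin{lemma}\label{W}
The manifold $W$ is acyclic over $\Z$, and $\pi_1(Y)\to\pi_1(W)$ is onto.
\end{lemma}

\pf Let $N=Y_0\setminus\{s<1\}$. The part of $W$ over $s\geq1$ is an interval bundle over $N/\iota$, and the rest is a truncated copy of $\A$. Hence $W$ is homotopy equivalent to the union of $N/\iota$ and $\A$ along the Klein bottle $\partial N/\iota$. In particular $\chi(W)=1$.

The fundamental group of the Klein bottle is generated by $\lambda$ and a glide $\alpha$, with $\alpha^2=q\mu$. Since $Y_0$ is a homology sphere, $H_1(N)$ is generated by $q\mu$. So $H_1(N/\iota)$ is generated by $\alpha$. The class $\lambda$ bounds a lifted Seifert surface in $N$, and it generates $\pi_1(\A)$. The Mayer--Vietoris sequence now gives $H_1(W)=0$. Thus $W$ is orientable, and since $\partial W$ is connected, duality shows that $H_3(W)=0$ and that $H_2(W)$ is free. As $\chi(W)=1$, we get $H_2(W)=0$.

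Finally, one of $\alpha$, $\alpha\lambda$ is trivial in $\pi_1(\A)$. By van Kampen's theorem, $\pi_1(N)$ then maps onto $\pi_1(W)$.
\epf

{\bf The two surgeries.} The product of the core of $Y$ with the $i^{\rm th}$ core of $\Omega$ gives a flat torus $T_i\subset M_0$. Within distance $\frac12$ of $T_i$, the metric $g_0$ is that of $(\mathbb H^3\times\mathbb H^3)/\Z^2$. One generator of $\Z^2$ is $\lambda$, a translation of length $\ell$ in the first factor. The other is
$$\gamma_i=(\mu,\lambda_i),$$
where $\mu$ acts with complex length $(2\ell+2\pi i)/q$. So $\gamma_i$ translates by a distance of order $q^{-2}$, and it rotates each factor through an angle of order $q^{-1}$.

Let $\partial_\tau$ be the corresponding infinitesimal screw motion, normalized so that its flow at time $4\pi/3$ is $\gamma_i$. It generates a free circle action near $T_i$. Let $P_i$ be the space of orbits within distance $1/q$ of $T_i$. This is a compact 5-manifold, a 4-disc bundle over a circle. After distances are multiplied by $q$, the metric converges to a flat one, $\lambda$ converges to a non-zero translation, and $q\partial_\tau$ converges to a screw field. This field rotates both normal planes, and its translation part is independent of $\lambda$. Hence the rescaled orbit spaces converge smoothly, and on $\partial P_i$,
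\begin{equation}\label{out}
\partial_{out}\log|\partial_\tau|\geq q/C ,
\end{equation}
where $\partial_{out}$ is the outward unit normal.

For $y_i\in P_i$, put $\varepsilon=\varepsilon_i=|\partial_\tau|(y_i)$, which is comparable to $q^{-2}$. Let $\varepsilon w$, $w\in\R^5$, be normal coordinates of the orbit space at $y_i$. Trivialize the circle bundle by radial parallel transport, and set $r=|w|$. For $r\leq q/C$,
\begin{equation}\label{Tay}
\varepsilon^{-2}g_0=d\tau^2+|dw|^2+\eta+O(r^2/q^2),\qquad
\eta=2\langle\zeta_i,w\rangle d\tau^2+2\mathcal F(w,dw)\,d\tau .
\end{equation}
Here $\zeta_i=\varepsilon\nabla\log|\partial_\tau|(y_i)$, $\mathcal F$ is a constant skew form, and both are $O(1/q)$. Set $R=q^{1/4}$. Remove the region $r\leq R$, insert the corresponding part of $\varepsilon^2g_S$, and interpolate on $R\leq r\leq2R$ with a radial cutoff function. For $r\leq q/C$, the resulting metric $\tg$ satisfies
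\begin{equation}\label{close}
\varepsilon^{-2}\tg-g_S=O(r/q),
\end{equation}
and each derivative costs a factor $r^{-1}$.

Doing this for $i=1,2$ gives a smooth family of metrics $\tg=\tg_y$, parametrized by $y\in P=P_1\times P_2$. The underlying manifold $M$ is obtained from $M_0$ by surgery on $\gamma_1$ and $\gamma_2$.

\begin{proposition}\label{top}
The manifold $M$ is diffeomorphic to $S^6$ if $k=0$, and to the connected sum of $k$ copies of $S^1\times S^5$ if $k\geq1$.
\end{proposition}

\pf By \eqref{Z}, $M=\partial Z$, where $Z$ is obtained from $Z_0$ by attaching 2-handles along the $\gamma_i$. Let $\Omega'$ be $\Omega$ with discs attached along its two cores. A solid torus with a disc attached to its core is contractible. Hence $\Omega'$ is homotopy equivalent to $H$ with discs attached along the $J_i$, that is, to a wedge of $k$ circles. By Lemma \ref{W}, the projection $Z\to\Omega'$ is a homology isomorphism for every system of local coefficients on $\Omega'$.

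Lemma \ref{W} also shows that
$$G=\pi_1(B)/\langle\!\langle\gamma_1,\gamma_2\rangle\!\rangle$$
maps onto both $\pi_1(M)$ and $\pi_1(Z)$. We claim that $\pi_1(Y)$ has trivial image in $G$. Let $\Pi$ be the fundamental group of the Dehn filling of $S^3\setminus K$ along $q\mu-2\lambda$. It is normally generated by $\mu$, its abelianization is $\Z_q$, and $\pi_1(Y)$ is its commutator subgroup. The element $\gamma_1$ acts on $\pi_1(Y)$ by conjugation by $\mu$, so the subgroup $[\mu,\pi_1(Y)]$ dies in $G$. This subgroup is normal in $\Pi$. In the quotient, $\mu$ is central and normally generates, so the quotient is cyclic. Therefore $[\mu,\pi_1(Y)]=\pi_1(Y)$, which proves the claim.

It follows that $G\cong\pi_1(\Omega')$, and that the maps $\pi_1(M)\to\pi_1(Z)\to\pi_1(\Omega')$ are isomorphisms. Hence $Z\to\Omega'$ is a homotopy equivalence. Realize its inverse by embedding a wedge of $k$ circles in the orientable 7-manifold $Z$. A regular neighborhood of the wedge is a boundary connected sum of $k$ copies of $S^1\times D^6$, or a ball if $k=0$. By general position, excision and duality, its complement is an h-cobordism from its boundary to $M$. Free groups have trivial Whitehead group, so the result follows from the s-cobordism theorem \cite{Mi}.
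\epf

\section{The Linearized Equation.}

Define a scale function $\rho\leq z_0$ on $M$ as follows. Near the Atiyah--Hitchin region let $\rho=\max(|x|,\ell)$, with $\rho=\ell$ on the compact core. Near the $i^{\rm th}$ Schwarzschild region let $\rho$ be the $g_0$-distance to the orbit $y_i$; this equals $\varepsilon_ir$ where $r$ is defined. Let $\rho=z_0$ wherever these quantities exceed $z_0$. Then $\rho\geq q^{-2}/C$ and $|\nabla^jRm|\leq C_j\rho^{-2-j}$.

Let $|h|_j$ denote the scale-invariant $C^{j,1/2}$ norm of $h$ on balls of radius $\rho/C$, pulled back by the exponential map. Set
$$\|h\|_j=\sup\rho^\nu|h|_j,\qquad \nu=\tfrac1{100}.$$
The error $E=Ric_{\tg}+2\tg$ satisfies
\begin{equation}\label{err}
\rho^2|E|_0\leq Cq^{-2/3}.
\end{equation}
Indeed, the left side is $O(\ell^{2/3})$ for $|x|\leq2\ell^{1/3}$, and it is $O(R/q)$ for $r\leq2R$ by \eqref{close}. Elsewhere the only error comes from the curvature of the connection form in \eqref{tw}. This contributes $O(\ell/\rho)=O(\ell^{2/3})$.

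Fix a radial function $\chi_0\geq0$ of compact support on the Schwarzschild space, normalized so that
\begin{equation}\label{norm}
\int\langle\chi_0\kappa_v,\kappa_{v'}\rangle=\langle v,v'\rangle .
\end{equation}
For $c=(c_1,c_2)\in\R^5\times\R^5$, let $\xi_c$ be the trace-free form on $M$ which equals $\chi_0\kappa_{c_i}$ on the $i^{\rm th}$ Schwarzschild region and vanishes elsewhere. Let $\mathcal H$ be the space of $C^{2,1/2}$ symmetric forms which are $L^2$-orthogonal to all $\xi_c$.

\begin{proposition}\label{lin}
For $q$ large and all $y\in P$, the map $(h,c)\mapsto\frac12Lh-\xi_c$ is an isomorphism from $\mathcal H\times\R^{10}$ onto the $C^{0,1/2}$ symmetric forms, and
\begin{equation}\label{est}
\|h\|_2+q^{-2\nu}|c|\leq(\log q)^3\,\|\rho^2(\tfrac12Lh-\xi_c)\|_0 .
\end{equation}
\end{proposition}

\pf The map has index $0$, so it suffices to prove \eqref{est}. If this fails, there is a sequence with $q\to\infty$ along which the left side equals $1$, while $f=\frac12Lh-\xi_c$ satisfies $\|\rho^2f\|_0\leq(\log q)^{-3}$. We show that $q^{-2\nu}c\to0$ and that $\rho^\nu|h|\to0$ along every sequence of points. This contradicts the Schauder estimates. After passing to subsequences, there are four cases.

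(i) On a Schwarzschild region, $\varepsilon^{\nu-2}h$ and $\varepsilon^\nu c_i$ converge to a solution of $\frac12Lh_\infty=\chi_0\kappa_{c_\infty}$ with $h_\infty=O(r^{-\nu})$. Pair this equation with $\kappa_v$. The boundary terms at infinity vanish, so $c_\infty=0$ by \eqref{norm}. Lemma \ref{S} and the orthogonality condition then give $h_\infty=0$.

(ii) In the Atiyah--Hitchin region, at scale $\ell$, the tensors $\ell^\nu h$ converge to a solution on $\A\times\R^2$ which is bounded and $O(|x|^{-\nu})$. It vanishes by Lemma \ref{AH}.

(iii) Suppose $\rho\to0$ at the chosen points, but neither (i) nor (ii) applies. Rescale so that $\rho=1$ at these points. Near $x=0$, the circle fibres and the curvature of the connection tend to zero. The components of $\rho^\nu h$ then converge to harmonic functions on $(\R^3\setminus0)\times\R^2$, bounded by $|x|^{-\nu}$; here the factor $\rho^\nu$ is evaluated at the chosen points. Near $T_i$, lift to $\mathbb H^3\times\mathbb H^3$. The components converge to harmonic functions on $\R^6\setminus\Sigma$, bounded by $dist(\cdot,\Sigma)^{-\nu}$, where $\Sigma$ is the limit of the preimages of the orbit $y_i$. According to the size of $q\rho$, this is a line, a periodic family of helices or lines, or a 2-plane.

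In every case the singular set has codimension at least 3. Since $\nu<1$, it is removable. The extended functions are bounded by the mean value property, and so are constant. They decay away from the singular set, and hence vanish.

(iv) It remains to show that $h\to0$ uniformly on $\{\rho\geq\rho_0\}$, for each fixed $\rho_0>0$. We do this by transferring $h$ to $Y_0\times Y_1$. Lift $h$ to $\mathcal T$. Cut it off where the distance to $\{x=0\}$, or to the preimages of the $T_i$, lies between $q^{-1/4}$ and $2q^{-1/4}$. On $s\leq1$ replace the result by its average over the $t$-circles, and interpolate on $1\leq s\leq2$. Averaging commutes with $L$, and the interpolation contributes an error $O(\ell)$.

On $s\leq1$, the metric \eqref{tw} and the product metric are circle bundles with the same base metric and the same fibre length. Their horizontal and vertical splittings identify invariant tensors on the two spaces. Under this identification the operators differ by $O(\ell\rho^{-2})\nabla+O(\ell\rho^{-3})$. We thus obtain a tensor $h^*$ on $Y_0\times Y_1$ for which, in the product metric,
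$$|Lh^*|\leq C\rho^{-2-\nu}\big((\log q)^{-3}+\mathbf 1_{\{\rho\leq3q^{-1/4}\}}\big).$$
Lift to $\mathbb H^3\times\mathbb H^3$. Since $\rho^{-2-\nu}$ is integrable in codimension 3, the $L^1$ norm of $Lh^*$ on any unit ball is $O((\log q)^{-3})$.

The heat operator satisfies $|e^{-TL}f|\leq e^{CT}e^{T\Delta}|f|$. For fixed $T>0$, the Gaussian bound for the scalar heat kernel therefore gives $\sup|Le^{-TL}h^*|\leq C_T(\log q)^{-3}$. By Lemma \ref{prod} and \eqref{diam},
$$\sup|e^{-TL}h^*|\leq C_T(\log q)^{-1}.$$
On the other hand, $h^*$ is bounded in $L^1$ on unit balls of $\mathbb H^3\times\mathbb H^3$, and in $C^2$ on $\{\rho\geq\rho_0/2\}$. So $e^{-TL}h^*\to h^*$ on $\{\rho\geq\rho_0\}$ as $T\to0$, uniformly in $q$. Hence $h^*\to0$ there. Since averaging changes $h$ by $O(\ell)$ on this set, $h\to0$ there as well.
\epf

We also need a uniform Hardy inequality.

\begin{lemma}\label{Hardy}
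Every smooth function $u$ on $(M,\tg)$ satisfies
$$\int\rho^{-2}u^2\leq C\int(|\nabla u|^2+u^2).$$
\end{lemma}

\pf For $m\geq3$ and $0\leq r_0\leq r_1/2$, one has
$$\int_{r_0}^{r_1}r^{-2}u^2\,r^{m-1}dr\leq C\int_{r_0}^{r_1}\big((\partial_ru)^2+r_1^{-2}u^2\big)\,r^{m-1}dr .$$
With $m=3$, this treats the region $C\ell\leq|x|\leq z_0$. Near $T_i$, the metrics $\tg$ and $g_0$ are uniformly equivalent outside $\{r\leq2\}$, and $u$ can be extended across this set in $M_0$ with comparable energy. Apply the inequality with $m=4$ to the distance from $T_i$. This treats the region $\rho\geq1/(Cq)$. It also bounds $q^2\int u^2$ over the tube of radius $1/(Cq)$ about the orbit $y_i$, so that the case $m=5$ can be applied on this tube. The Poincar\'e inequality on fixed compact subsets of $\A$ and of the Schwarzschild space treats the remaining cores.
\epf

\section{Proof of Theorems \ref{t1} and \ref{t2}.}

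We fix the gauge in a way that preserves the variational structure. Unless otherwise indicated, norms, volume forms and operators are those of $\tg=\tg_y$. For $g=\tg+h$, put $X=\beta h$ and
$$\mathcal S_y(g)=\int(scal_g+8)\,dV_g-\frac12\int|X|^2 .$$
The critical points of the first term are the solutions of $Ric_g=-2g$. Define $\Phi(h)$ by
$$D\mathcal S_y|_g(\dot g)=-\int\big\langle\Phi(h)-\tfrac12(tr\,\Phi(h))\tg,\ \dot g\big\rangle .$$
The gauge term contributes $\delta^*\beta h$ to $\Phi$. Hence $\Phi(h)=E+\frac12Lh+Q(h)$, where $Q$ consists of contractions of $E$ with $h$ and of terms at least quadratic in $h$. By \eqref{err},
$$\|\rho^2(Q(h)-Q(h'))\|_0\leq C\big(q^{-2/3}+q^{2\nu}(\|h\|_2+\|h'\|_2)\big)\|h-h'\|_2$$
as long as the factor in parentheses is small.

Proposition \ref{lin} and the contraction mapping principle now give a solution $(h,c)\in\mathcal H\times\R^{10}$ of
\begin{equation}\label{LS}
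\Phi(h)=\xi_c ,
\end{equation}
unique subject to $\|h\|_2+q^{-2\nu}|c|\leq C(\log q)^3q^{-2/3}$. In particular,
\begin{equation}\label{hs}
|h|_2\leq q^{-3/5}
\end{equation}
everywhere. The metric $g_y=\tg_y+h$ is smooth by elliptic regularity, and depends smoothly on $y$ by the implicit function theorem.

We have to find $y$ for which $c$ and $X$ vanish. We first show that $X$ is controlled by $c$.

\begin{lemma}\label{gauge}
One has $\|X/\rho\|_{L^2}\leq C\|\xi_c\|_{L^2}$. In particular, if $c=0$ then $Ric_{g_y}=-2g_y$.
\end{lemma}

\pf Test \eqref{LS} against $\mathcal L_Xg$. The first term of $\mathcal S_y$ is diffeomorphism invariant, so
$$\int\langle X,\beta(\mathcal L_Xg)\rangle=\int\langle\xi_c,\mathcal L_Xg\rangle .$$
Now $\beta(\mathcal L_X\tg)=\nabla^*\nabla X+2X-E(X)$, while $|\mathcal L_Xh|\leq Cq^{-3/5}(|\nabla X|+|X|/\rho)$. Integrate by parts, and use \eqref{err} and Lemma \ref{Hardy}. The left side is then at least $\frac12\|X\|_{H^1}^2$, and the right side is at most $C\|\xi_c\|_{L^2}\|X\|_{H^1}$. A further application of Lemma \ref{Hardy} gives the estimate. If $c=0$, then $X=0$, so $g_y$ is critical for the first term of $\mathcal S_y$.
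\epf

In the next two proofs we work near the $i^{\rm th}$ Schwarzschild region, in units where $\varepsilon_i=1$. The volume form there is comparable to $r^4dr$. The first result identifies $c_i$ with the force exerted by the background on a small black hole.

\begin{lemma}\label{force}
With $C_0=\frac{8\pi}3vol(S^4)$, one has $c_i=-C_0\zeta_i+O(q^{-11/10})$, uniformly in $y$.
\end{lemma}

\pf Let $|v|=1$. Pair \eqref{LS}, using the metric $g_S$, with $\chi\kappa_v$, where $\chi$ cuts off between $r=q^{1/2}$ and $r=2q^{1/2}$. By \eqref{norm}, the right side gives $\langle c_i,v\rangle$.

By \eqref{close} and \eqref{hs},
$$\Phi(h)=E+\tfrac12L_{g_S}h+O\big(r^{-1}q^{-8/5}+r^{-2}q^{-6/5}\big).$$
Since $\kappa_v=O(r^{-4})$, the last term contributes $O(q^{-6/5})$. Since $L_{g_S}\kappa_v=0$, integration by parts shows that the middle term contributes $O(q^{-3/5}q^{-1/2})$.

The form $E$ is pure trace for $r\leq R$ and zero for $r\geq2R$, so only the annulus $R\leq r\leq2R$ contributes. There $E$ equals, up to $O(q^{-2})$, the flat operator $\frac12\nabla^*\nabla-\delta^*\beta$ applied to $\tg-g_S$. The spherically symmetric part of $\tg-g_S$ pairs to zero with $\kappa_v$. Modulo $O(r^2/q^2)$, the other part is the form $\eta$ of \eqref{Tay} multiplied by the interpolating cutoff. Integrating by parts, we find that up to $O(q^{-3/2})$ the contribution of $E$ is
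$$\int_{r=2R}\tfrac12\big(\langle\eta,\partial_r\kappa_v\rangle-\langle\partial_r\eta,\kappa_v\rangle\big)-\kappa_v(\beta\eta,\partial_r).$$
Here $\beta\eta=\zeta_i$. By \eqref{kas}, the leading term of the integrand is
$$-r^{-4}\big(\tfrac{15}2\langle\zeta_i,n\rangle\langle v,n\rangle+\tfrac12\langle\zeta_i,v\rangle\big).$$
Its mean over $S^4$ is $-2r^{-4}\langle\zeta_i,v\rangle$, and the result follows.
\epf

Now define the reduced action on $P$ by $I(y)=\mathcal S_y(g_y)$.

\begin{lemma}\label{der}
If $y_i$ moves with velocity $\varepsilon_iv$, $|v|=1$, and the other point is fixed, then
$$\dot I=\varepsilon_i^4\big(2\langle c_i,v\rangle+O(q^{-3/8}|c|)\big).$$
\end{lemma}

\pf We first identify the manifolds for nearby values of $y$. Transport the frame defining $w$, and the origin of $\tau$, in parallel along the path. By the smooth convergence of the rescaled orbit spaces, the coordinates $(\tau,w)$ of a fixed point of $M_0$ then move with velocity $-v+O(r/q)$. In fixed coordinates, the derivative of $\tg$ is $O(1/q)$ on $r\leq4R$. Identify the manifolds by the identity of $M_0$ outside $\{r\leq4R\}$, and by the flow of $-\nabla u_v=-v+O(r^{-3})$ on $r\leq3R$, interpolating the velocities in between. Since $R^{-4}=1/q$, the form $\dot{\tg}$ is supported in $r\leq4R$, and there
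\begin{equation}\label{dot}
\dot{\tg}=-2\kappa_v+O(1/q),\qquad \beta\dot{\tg}=O(1/(qr)).
\end{equation}

The derivative $\dot I$ has two parts. The variation of $g_y$ contributes $-\int\langle\xi_c,\dot{\tg}+\dot h\rangle$, by \eqref{LS}. Differentiating the condition $h\in\mathcal H$ gives $\int\langle\xi_c,\dot h\rangle=O(q^{-3/5}|c|)$. By \eqref{norm} and \eqref{dot}, this part is therefore $2\langle c_i,v\rangle+O(q^{-3/5}|c|)$.

The second part is the variation of the gauge term with respect to $\tg$, with $g$ held fixed. In this variation,
$$\dot X=-\beta\dot{\tg}+O(|h||\nabla\dot{\tg}|+|\nabla h||\dot{\tg}|).$$
By \eqref{hs} and \eqref{dot}, the second part is bounded by
$$C\int_{r\leq4R}\frac{|X|}r\big(q^{-1}+q^{-3/5}r^{-4}\big)\leq C\big(R^{5/2}q^{-1}+q^{-3/5}\big)\|X/\rho\|_{L^2}.$$
The estimate of Lemma \ref{gauge} is scale invariant, and $\varepsilon_1$, $\varepsilon_2$ are comparable. So $\|X/\rho\|_{L^2}\leq C|c|$ in the present units. Restoring the scale gives the factor $\varepsilon_i^4$.
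\epf

\noindent{\bf Proof of Theorems \ref{t1} and \ref{t2}.}

\medskip

Let $y$ be a maximum point of $I$ on the compact set $P$. Suppose $y_i\in\partial P_i$, and let $v$ be the outward unit normal there. By \eqref{out}, $\langle\zeta_i,v\rangle\geq1/(Cq)$. Lemma \ref{force} gives $\langle c_i,v\rangle\leq-1/(Cq)$ and $|c|\leq C/q$. By Lemma \ref{der}, $I$ then increases when $y_i$ moves inward, which is impossible.

Thus $y$ is an interior critical point. Lemma \ref{der} gives $|c|\leq Cq^{-3/8}|c|$, so that $c=0$. By Lemma \ref{gauge},
$$Ric_{g_y}=-2g_y ,$$
and $M$ has the required diffeomorphism type by Proposition \ref{top}. Finally, the construction and \eqref{hs} give
$$vol(M,g_y)=(1+o(1))\,vol(Y_0)\,vol(\Omega)=(1+o(1))\,q\,vol(S^3\setminus K)\,vol(H\setminus(J_1\cup J_2)),$$
where the last two volumes are those of the complete hyperbolic metrics. This tends to infinity with $q$.
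\epf

\begin{remark}
{\rm For $k=0$, the Atiyah--Hitchin region contributes $\chi(\A)\chi(\partial\Omega)=-2$ to the Euler characteristic, and each Schwarzschild region contributes $2$. The total is $\chi(S^6)$, as it must be. The restriction to dimension 6 comes from the choice of $\Omega$: we needed a hyperbolic manifold with geodesic boundary which becomes contractible when discs are attached along short geodesics. Dehn surgery provides these in dimension 3. We do not know whether spheres of other dimensions $n\geq4$ carry solutions of \eqref{ein}.}
\end{remark}


\end{document}
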